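# A polynomial-time Bethe transform for the Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic spin‑½ Heisenberg chain on $N$ sites is diagonalized to error $\varepsilon$ by a quantum circuit of size $\mathrm{poly}(N,\log(1/\varepsilon))$. In particular, every Bethe eigenstate can be prepared efficiently. The Bethe equations of any prescribed state can be solved in classical polynomial time, and the chain can be exponentially fast-forwarded. The main step is an orthogonality relation for the separated equation. It implies that polynomially many bounded conserved charges distinguish all eigenstate multiplets at inverse-polynomial resolution. No string hypothesis is used.

## 1. Introduction

Let $H=\sum_{j\in\mathbb Z/N}\mathrm{SWAP}_{j,j+1}$ act on $N\ge2$ qubits. The Bethe ansatz writes an eigenvector with $M$ magnons as a sum of $M!$ plane waves. Can these eigenvectors be prepared by circuits of polynomial size?

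### Previous results

- The algorithm of Van Dyke et al. has polynomial size, but its success probability decays exponentially or faster [4].
- Algebraic Bethe circuits use gates on up to $M+1$ qubits [5]. The deterministic circuit of Raveh and Nepomechie uses $\binom NM-1$ rotations [6].
- Efficient circuits are known for free fermions and a few special interacting models; see [7].
- Lutz, Piroli, Styliaris and Cirac [7] proposed adiabatic preparation using conserved charges, with numerical evidence for Richardson–Gaudin models. They note that their protocol does not apply to Heisenberg chains, whose local charges have exponentially many terms. They also leave open whether Bethe equations can be solved in polynomial time.
- Recent Lee–Yang gap theorems give efficient quantum algorithms for ground energies of bipartite Heisenberg antiferromagnets [8]. They do not address excited states.
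- Mukhin, Tarasov and Varchenko proved that the transfer matrix has simple spectrum on highest-weight vectors. Chernyak, Leurent and Volin labelled the solutions by standard tableaux [9]. These results are qualitative.
- Exponential fast-forwarding is known for commuting, quadratic and certain other structured Hamiltonians [10]. It fails generically [11].

### New results

A *spin path* is a sequence $\alpha=(S_1,\dots,S_N)$ with $S_1=\frac12$ and $S_k=S_{k-1}\pm\frac12\ge0$. The pairs $(\alpha,m)$ with $m\in\{-S_N,\dots,S_N\}$ label the Schur basis of $N$ qubits.

**Theorem 1.** There is an orthonormal basis $\psi_{\alpha,m}$ of joint eigenvectors of $H$, the transfer matrix, $\mathbf S^2$ and $\mathbf S^z$ with the following property. The map $|\alpha,m\rangle\mapsto\psi_{\alpha,m}$ is implemented to operator-norm error $\varepsilon$ by a circuit, with ancillas, of size $\mathrm{poly}(N,\log(1/\varepsilon))$. The circuit can be constructed classically in time $\mathrm{poly}(N,\log(1/\varepsilon))$.

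**Theorem 2.** Given $\alpha$, a deterministic classical algorithm computes the energy, the transfer-matrix eigenvalue, and the Baxter polynomial, whose zeros are the Bethe roots. It reaches coefficientwise error $\varepsilon$ in time $\mathrm{poly}(N,\log(1/\varepsilon))$.

**Corollary 3.** The evolution $e^{-iTH}$ can be implemented to error $\varepsilon$ with $\mathrm{poly}(N,\log(2+|T|),\log(1/\varepsilon))$ gates.

The corollary follows by the standard argument [10]. Invert the circuit, compute the energy reversibly from $\alpha$, apply the phase, uncompute, and apply the circuit.

These results concern the isotropic chain; we do not treat the anisotropic XXZ chain. The polynomial exponents are large and have not been optimized.

### Method

Terras [1], extending Maillet and Sanchez de Santos [2], constructs a factorizing Drinfel'd twist as the change of basis that diagonalizes the entry $D(u)$ of the monodromy matrix. She controls this basis by Sklyanin's functional Bethe ansatz [3]. She then assembles the twist one site at a time from partial twists that solve linear equations.

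Her twist is triangular, and singular for the homogeneous chain. We diagonalize the Hermitian family $A(u)+D(u)$, also one site at a time. The separated equation, used for all auxiliary spins at once, gives a quantitative form of simplicity of the spectrum (§§2–4). This makes the linear equations for the partial twists, which are now unitary, efficiently solvable (§5).

## 2. The separated equation

Fix real inhomogeneities $z_1,\dots,z_N\in[-R,R]$, where $R\ge1$. Unless other arguments are shown, "poly" denotes a bound $(N+R)^C$ with $C$ absolute. Put
$$w(u)=\prod_j(u-z_j),\qquad f^\pm(u)=f(u\pm\tfrac i2),\qquad \nu_n=\tfrac{n+1}2 .$$
Let $\vec J$ be the Hermitian spin-$n/2$ generators on $V_n=\mathbb C^{n+1}$. Define
$$L_j(u)=u+i\vec J\cdot\vec\sigma_j,\qquad \mathbf T_n(u)=\operatorname{tr}_{V_n}L_N(u-z_N)\cdots L_1(u-z_1).$$
Thus $\mathbf T_0=w$. Set $\mathbf T_{-1}=0$ and $\mathbf t=\mathbf T_1$. We use three standard facts [12].

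**(F1)** All $\mathbf T_n(u)$ commute with each other and with $SU(2)$. For $z=0$ one has $H=i\,\mathbf t'(i/2)\mathbf t(i/2)^{-1}$, and $\mathbf t(i/2)$ is unitary.

**(F2)** For $n\ge0$ and $\lambda=u+i\nu_n$,
$$\mathbf t(\lambda)\mathbf T_n(u)=w^-(\lambda)\,\mathbf T_{n+1}^+(u)+w^+(\lambda)\,\mathbf T_{n-1}^-(u).\tag{1}$$

**(F3)** Let $G_\theta$ act on the spin-$j$ summand of $V_n\otimes V_n$ by $\prod_{l=1}^j\frac{l+\theta}{l-\theta}$. For two auxiliary spaces acting on one site, and $u-v=i\theta$,
$$G_\theta L^{(1)}(u)L^{(2)}(v)=L^{(1)}(v)L^{(2)}(u)G_\theta .$$

The generators $-\overline{J^a}$ are unitarily equivalent to the $J^a$, so $\mathbf T_n(x)$ is Hermitian for real $x$. Joint eigenvalues are therefore real polynomials $T_n(u)$. By (1), they are determined by $t=T_1$. Expanding the trace gives, on a state of total spin $S$,
$$t=2w+\big(\tfrac{3N}4-S(S+1)\big)u^{N-2}+\text{lower terms}.\tag{2}$$

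The separated equation of the functional Bethe ansatz is Baxter's equation
$$w^-(u)\,y(u+i)+w^+(u)\,y(u-i)-t(u)\,y(u)=0.\tag{3}$$
Put $d=\frac N2-S$ and $d'=\frac N2+S+1$. The next lemma is known [13]; we include a short proof.

**Lemma 4.** Equation (3) has real monic polynomial solutions $Q,P$ of degrees $d,d'$, and
$$T_n(u)=\frac{P(u+i\nu_n)Q(u-i\nu_n)-Q(u+i\nu_n)P(u-i\nu_n)}{i(d'-d)}.\tag{4}$$

*Proof.* Use the basis with $J^-e_k=(k+1)e_{k+1}$ and $J^+e_k=(n-k+1)e_{k-1}$. The trace of a monomial of degree $l$ in $\vec J$ is a sum over $0\le k\le n$ of a polynomial in $(k,n)$ of degree at most $l$. Hence $T_n(u)$ is a polynomial in $(u,n)$ that vanishes at $n=-1$.

Write $T_n(u)=\mathcal T(u+i\nu_n,u-i\nu_n)$. By (1) and its conjugate, $\mathcal T$ solves (3) in each variable.

By (2), the operator in (3) sends $u^j$ to $-(j-d)(j-d')u^{N+j-2}$ plus lower terms. Polynomial solutions thus have degree $d$ or $d'$, and form a space of dimension at most two. Since $\mathcal T$ is nonzero and vanishes on the diagonal, the dimension is two and $\mathcal T$ is a multiple of the determinant in (4). The condition $T_0=w$ fixes the multiple. ∎

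Normalize $P$ to have no $u^d$ term. Then $Q$ and $P$ are obtained from $t$ and $w$ by back substitution in (3), dividing only by nonzero integers. The Plücker relation applied to (4) gives
$$T_n^+T_n^-=T_{n-1}T_{n+1}+w(u+i\nu_n)\,w(u-i\nu_n).\tag{5}$$

## 3. An orthogonality relation

**Proposition 5.** Let $t,\tilde t$ be eigenvalues with the same total spin. Put $q=\tilde t-t$ and $\Psi=q/(w^+w^-)$. Then
$$\sum_{n\ge0}\int_{\mathbb R}T_n(x)\,\tilde T_n(x)\,|\Psi(x+i\nu_n)|^2\,dx=0.\tag{6}$$

Comparing two Baxter equations is a familiar source of orthogonality relations [14]. What matters in (6) is that the weight is nonnegative.

*Proof.* By (2), $\deg q\le N-3$. Define
$$\Omega_n(u)=\frac{T_n\tilde T_{n+1}^+-\tilde T_nT_{n+1}^+}{w^+(u+i\nu_n)},\qquad I_n=\int_{\mathbb R-i/2}\Omega_n(u)\Psi(u-i\nu_n)\,du .$$
Cross-multiplying the two copies of (1) and subtracting gives
$$\Psi(u+i\nu_n)\,T_n\tilde T_n=\Omega_n(u)-\Omega_{n-1}(u-\tfrac i2).\tag{7}$$
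For $n\ge1$, the integrand of $I_n$ has no poles in $-\frac12\le\operatorname{Im}u\le0$, so its contour can be moved to $\mathbb R$. Multiply (7) by $\Psi(x-i\nu_n)=\overline{\Psi(x+i\nu_n)}$ and integrate. The $n$th term of (6) is then $I_n-I_{n-1}$.

For $n=0$, the integrand of $I_0$ simplifies to $q^+q^-/(w(u+i)w(u-i))$. Moving its contour gives
$$I_0=\int_{\mathbb R}\Big|\frac{q(x+i/2)}{w(x+i)}\Big|^2dx,$$
which is the zeroth term of (6). The partial sums of (6) are therefore the $I_n$.

By (4), $T_n$ and $\tilde T_n$ have total degree $N+1$ in $(u,n)$, with the same top homogeneous part. So the numerator of $\Omega_n$ has total degree at most $2N+1$. The integrand of $I_n$ is then $O((|u|+n)^{-2})$, and $I_n\to0$. ∎

## 4. Bounded charges separate the spectrum

### 4.1 The charges

For $n\ge1$ put
$$\ell(u)=\frac{L(u+i/2)}{u+i\nu_n}=1-\frac{2i\nu_n}{u+i\nu_n}\,\Pi ,\tag{8}$$
where $\Pi$ is the orthogonal projection of $V_n\otimes\mathbb C^2$ onto spin $\frac{n-1}2$. Then $\ell(u)^\dagger=\ell(\bar u)^{-1}$. Define
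$$\mathbf b_n(u)=\frac{\mathbf T_n^+(u)}{w(u+i\nu_n)},\qquad \mathbf B_n(u)=\mathbf b_n(u)\,\mathbf b_n(\bar u).$$
Related products generate the quasilocal charges of [15].

For real $x$, the operator $\mathbf b_n(x)$ is the trace over $V_n$ of a product of $N$ unitaries.

For $\mathbf B_n(u)$, suppose $\theta=2\operatorname{Im}u\in(-1,1)$. Then $G_\theta$ is positive definite, with condition number at most $(n+1)^2/(1-|\theta|)$. By (F3), $\mathcal L=\ell^{(1)}(u-z_j)\ell^{(2)}(\bar u-z_j)$ satisfies $\mathcal L^\dagger G_\theta\mathcal L=G_\theta$. Hence $G_\theta^{1/2}\mathcal LG_\theta^{-1/2}$ is unitary. The same $G_\theta$ works at every site, so $\mathbf B_n(u)$ is the trace over $V_n\otimes V_n$ of a product of $N$ unitaries.

**Theorem 6 (separation).** Given $N$ and $R$, one can list in polynomial time a set of charges $\mathbf b_n(x)$ and $\mathbf B_n(u)$, with
$$x\in\mathbb R,\qquad n,|x|,|u|\le\mathrm{poly},\qquad |\operatorname{Im}u|\le\tfrac12-1/\mathrm{poly},$$
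having the following property. For every $z\in[-R,R]^N$ and all eigenvalues $t\ne\tilde t$, the corresponding eigenvalues of some listed charge differ by at least $1/\mathrm{poly}$.

The rest of this section proves Theorem 6. If the charges of two states are close, we show that $T_n$ and $\tilde T_n$ are close in the weighted norm of (6). This is incompatible with their orthogonality.

### 4.2 Normalization and regularity

Let $\Sigma=\{|\operatorname{Im}u|\le\frac12\}$, and put
$$g_1(u)=(1+i)\frac{\Gamma(\frac34-\frac{iu}2)}{\Gamma(\frac14-\frac{iu}2)},\qquad g(u)=\prod_jg_1(u-z_j),\qquad g^*(u)=\overline{g(\bar u)} .$$
The function $g$ is holomorphic and nonzero for $\operatorname{Im}u>-\frac12$, and $g^+g^-=w$. By Stirling's formula, $g_1(u)=\sqrt u\,(1+O(1/|u|))$ as $u\to\infty$ in that half-plane. Set
$$\tau_n(u)=\frac{T_n(u)}{g(u+i\nu_n)\,g^*(u-i\nu_n)},\qquad\tau_{-1}=0.$$
This function is real on $\mathbb R$, holomorphic for $|\operatorname{Im}u|<1+\frac n2$, and bounded on $\Sigma$. Moreover $|\tau_n(x\pm\frac i2)|=|T_n^+(x)/w(x+i\nu_n)|\le n+1$. The maximum principle and (5) give
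$$|\tau_n|\le n+1\ \text{ on }\Sigma,\qquad \tau_n^+\tau_n^-=1+\tau_{n-1}\tau_{n+1}.\tag{9}$$

For $n\ge1$, let $b_n$ and $B_n$ denote the eigenvalues of the charges, and put
$$a_n(u)=\overline{b_n(\bar u)}=\frac{T_n^-(u)}{w(u-i\nu_n)},\qquad Y_n=\tau_{n-1}\tau_{n+1},\qquad F_n=1+Y_n.$$
Then $F_n=\tau_n^+\tau_n^-=a_nb_n$ is rational, and $B_n=\overline{a_n}\,b_n$.

**Lemma 7.** The functions $F_n,\ F_n',\ F_n'',\ a_n'b_n,\ a_nb_n'$ on $\Sigma$, and $b_n'$ on $\mathbb R$, are bounded by $\mathrm{poly}(N,n)$. If $|\operatorname{Re}u|\ge R+N(n+1)$, then $a_n(u)$ and $b_n(u)$ are within $2N(n+1)^2/(|\operatorname{Re}u|-R)$ of $n+1$.

*Proof.* Suppose a rational function is bounded by $M$ on a horizontal line, and has at most $N$ poles on one side, all at distance at least $\frac12$. Multiply by the Blaschke product of these poles and apply the maximum principle. This bounds the function by $2M$ within distance $1/(8N)$ of the line on that side.

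Apply this to $b_n$ on $\mathbb R$. Apply it also to $F_n$ on the boundary of $\Sigma$; by (9), $|F_n|\le(n+1)^2$ on $\Sigma$. Cauchy's estimates then bound $b_n'$, $F_n'$ and $F_n''$. Next,
$$a_n'b_n=\sum_{\zeta:\,T_n^-(\zeta)=0}\frac{F_n(u)}{u-\zeta}-\sum_j\frac{F_n(u)}{u-z_j-i\nu_n}.$$
Each term is $O(N(n+1)^2)$ on $\Sigma$. When $|u-\zeta|<1/(16N)$, this follows from the maximum principle on the disc of radius $1/(8N)$ about $u$. Also $a_nb_n'=F_n'-a_n'b_n$.

The last assertion follows by multiplying the $N$ factors (8). ∎

By Lemma 7, $b_n$ on $\mathbb R$ and $B_n$ on $\Sigma$ have polynomial Lipschitz constants, and are nearly independent of the state for large $|\operatorname{Re}u|$. Taking a sufficiently fine and wide grid, we see that Theorem 6 follows from the next statement.

**Claim.** There are $n_0\le\mathrm{poly}$ and $\delta\ge1/\mathrm{poly}$ such that the inequalities
$$\sup_{\mathbb R}|\tilde b_n-b_n|\le\delta,\qquad \sup_\Sigma|\tilde B_n-B_n|\le\delta\qquad(1\le n\le n_0+1)\tag{10}$$
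imply $t=\tilde t$.

We choose $n_0$ first, and put $K=n_0+3$ and $\kappa=1/(16K^2)$. We then choose $X$, $1/\eta$ and $1/\delta$, in this order, as sufficiently large fixed powers of $N+R$.

Assume (10), and write $\Delta_n=\tilde\tau_n-\tau_n$. Note that $\Delta_0=0$. By the maximum principle, on $\Sigma$ we have
$$|\Delta_n|\le\delta\quad(n\le n_0+1),\qquad |\tilde F_n-F_n|\le2K\delta\quad(n\le n_0).\tag{11}$$

### 4.3 Equal spins and large $n$

Put $q=\tilde t-t$, $p=\tilde b_1-b_1=q^+/w(u+i)$, and $R_0=R+4N+1$. The function $p$ is holomorphic in the upper half-plane. The function $p(u)w(u+i)/w(u-i)$ is holomorphic in the lower half-plane and has the same modulus on $\mathbb R$. For $|u|\ge R_0$ we have $|w(u-i)/w(u+i)|\le2$.

It follows that $|p|\le2\delta$ for $|u|\ge R_0$. By (2), the coefficient of $u^{-2}$ in $p$ is the integer $S(S+1)-\tilde S(\tilde S+1)$. Its modulus is at most $2\delta R_0^2<1$. Hence $S=\tilde S$ and $p=O(u^{-3})$.

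Write $\|\cdot\|$ for the $L^2(\mathbb R)$ norm. In a half-plane Hardy space, the $L^2$ norm on each horizontal line is at most the boundary norm. Apply this to the two functions above and use the mean-value inequality on unit discs. We get $|p(u)|\le C\|p\|$ for $|u|\ge R_0+1$. The maximum principle for $u^3p(u)$ then gives
$$|p(u)|\le C\|p\|\,(R_0/|u|)^3\qquad(|u|\ge R_0+1).$$

Define
$$\varphi(u)=\frac{q(u)}{g(u+i)g(u-i)}=p^-(u)\frac{g(u)}{g(u-i)},$$
$$f_n(u)=\tau_n(u)\varphi(u+i\nu_n),\qquad h_n(u)=\Delta_n(u)\varphi(u+i\nu_n).$$
The function $f_0=q^+/\big(g^*(u-\frac i2)\,g(u+\frac{3i}2)\big)$ is holomorphic on $\Sigma$, and $|f_0|=|p|$ on $\mathbb R$.

For $\operatorname{Im}u\ge N+1$, Stirling's formula bounds $|g(u)/g(u-i)|$ by an absolute constant. So for $n\ge2R_0+2$,
$$\|f_n\|^2+\|h_n\|^2\le CR_0^6\,n^{-3}\|f_0\|^2.$$
We can therefore fix $n_0=O(R_0^3)$ so that
$$\sum_{n>n_0}\|h_n\|^2\le\tfrac14\|f_0\|^2.\tag{12}$$

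Since $g^+g^-=w$, Proposition 5 reads $\sum_n\int f_n\overline{(f_n+h_n)}=0$. By Cauchy–Schwarz,
$$\sum_n\|f_n\|^2\le\sum_n\|h_n\|^2.\tag{13}$$

### 4.4 From absolute to relative error

On the real axis $\tau_n$ may be exponentially small, so (11) does not suffice to compare $h_n$ with $f_n$. This is where the charges $\mathbf B_n$ are needed. Put $E_n=\tau_{n+1}^-+\tau_{n-1}^+$.

**Lemma 8.** For $1\le n\le n_0$ and $x_0\in\mathbb R$, either $|E_n(x_0)|\le1/(2K)$ or $|\Delta_n(x_0)|\le\kappa|\tau_n(x_0)|$.

*Proof.* Drop the index $n$ from $a,B,F,Y$, and let $\rho=\tilde a/a=\tilde\tau_n^-/\tau_n^-$. In this proof, "poly" bounds do not depend on $\eta$ or $\delta$.

Call a point $u$ with $0\le\operatorname{Im}u\le\frac12$ an *anchor* if $|\tau_n^-(u)|\ge\eta^2$ or $|\operatorname{Re}u|\ge X$. By (11) and Lemma 7, $|\rho-1|\le\kappa/4$ at every anchor. The following points are anchors.

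1. *Real points with $|F|\ge\eta$.* There $|F|=|\tau_n^-|^2$.
2. *Points $x+\frac i2$ with $\big||Y|-1\big|\ge\eta$.* By (9), $|Y(x+\frac i2)|^2=(1+\tau_n\tau_{n-2})(1+\tau_n\tau_{n+2})(x)$. So $|\tau_n(x)|<\eta^2$ forces $\big||Y|-1\big|\le K\eta^2<\eta$.
3. *Zeros of $Y$.* A real zero is covered by item 1. A nonreal zero $u$ is a zero of $\tau_m$ for some $m=n\pm1\ge1$, because $\tau_0$ has only real zeros in $\Sigma$. Then (9) gives $\tau_n\tau_{n\pm2}=-1$ at $u-\frac i2$, so $|\tau_n^-(u)|\ge1/K$.

Let $u_0=x_0+\frac i2$. We may assume that $|E_n(x_0)|>1/(2K)$ and that $u_0$ is not an anchor. On $\mathbb R$, (9) gives
$$\tau_{n+1}^+E_n=F^++\tau_n\tau_{n+2},\qquad|\tau_{n+1}^+|^2=1+\tau_n\tau_{n+2}.$$
Hence $|F(u_0)|\ge1/(3K)$.

*Step 1. In the box $\{|\operatorname{Re}u|\le X,\ 0\le\operatorname{Im}u\le\frac12\}$, there is a path from $u_0$ to an anchor along which $|F|\ge\eta$.*

We stop the following construction as soon as it meets an anchor. Move right along the top side until $|F|=1/(4K)$. The segment traversed has length at most $2X$, so it contains a point $u_1$ with $|Y'(u_1)|\ge1/(24KX)$. By item 2, $\big||Y(u_1)|-1\big|<\eta$.

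At $u_1$, either the rightward or the downward derivative of $|Y|$ has modulus at least $|Y'(u_1)|/\sqrt2$. Move from $u_1$ a distance $\sqrt\eta$ in that direction. By Lemma 7, $|Y|$ changes by at least $\sqrt\eta/(48KX)-\eta\cdot\mathrm{poly}\ge2\eta$, while $|F|$ stays above $\eta$. We reach a point $u_2$ with $\big||Y(u_2)|-1\big|\ge\eta$.

Consider the radial path from $Y(u_2)$ to $0$ if $|Y(u_2)|<1$, and to $\infty$ otherwise. The nonconstant rational function $Y$ is a branched covering of the sphere, so this path lifts to a path starting at $u_2$. Along the lift, $|F|\ge\big||Y|-1\big|\ge\eta$. Since $Y$ has no pole in the box, the lift reaches a zero of $Y$ in the box or meets its boundary. By items 1–3 and the definition, the point reached is an anchor.

*Step 2. The function $\rho$ is nearly constant along this path.*

Let $r=\eta^2$. At points of $\Sigma$ within $2r$ of the path, $|F|$ and $|\tilde F|$ are at least $\eta/4$. There Lemma 7 gives $|\rho'/\rho|\le\mathrm{poly}/\eta$. Translate the path by $-ir$. This changes $\log\rho$ at each endpoint by at most $\eta\cdot\mathrm{poly}$.

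Every disc of radius $r$ centred on the translated path lies in $\Sigma$. On such a disc, (10), (11) and $|B|=|F|$ give
$$\frac{\bar\rho}{\rho}=\frac{\tilde B}{B}\cdot\frac F{\tilde F}=1+O(K\delta/\eta).$$
So the harmonic function $\arg\rho$ oscillates by $O(K\delta/\eta)$ on the disc. The interior gradient estimate gives $|\rho'/\rho|=O(K\delta/(\eta r))$ on the concentric disc of radius $r/2$.

Take a square grid of mesh $r/4$. Join the endpoints of the translated path through the squares that it meets, using each square at most once. The new path has length $O(X/r)$ and stays within $r/2$ of the translated path.

Altogether, $\log\rho$ changes between the anchor and $u_0$ by at most
$$\eta\cdot\mathrm{poly}+O(KX\delta/\eta^5)\le\kappa/4.$$
Thus $|\rho(u_0)-1|\le\kappa$. Since $\rho(u_0)=\tilde\tau_n(x_0)/\tau_n(x_0)$, the lemma follows. ∎

### 4.5 Proof of the Claim

Fix $1\le n\le n_0$, and define
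$$Z_+=\Delta_nf_{n+1}^-=h_n\tau_{n+1}^-,\qquad Z_-=-\Delta_nf_{n-1}^+=-h_n\tau_{n-1}^+.$$
These are holomorphic on the upper and lower halves of $\Sigma$ respectively, and are $O(|u|^{-3})$. On $\mathbb R$ we have $Z_+-Z_-=h_nE_n$.

Shifting the argument by $iy$ multiplies the Fourier transform at frequency $k$ by $e^{-ky}$. So the negative frequencies of $Z_+$ are dominated by those of $Z_+(\cdot+\frac i2)$. Likewise, the positive frequencies of $Z_-$ are dominated by those of $Z_-(\cdot-\frac i2)$. Plancherel's theorem and (11) give
$$\|Z_+\|\le\delta\|f_{n+1}\|+\delta\|f_{n-1}\|+\|h_nE_n\|.$$
By Lemma 8 and $|E_n|\le2K$,
$$\|h_nE_n\|\le\frac{\|h_n\|}{2K}+2K\kappa\|f_n\|.$$
By (9), $h_n=\tau_{n+1}^+Z_+-\tau_{n+2}\Delta_nf_n$, so $\|h_n\|\le K\|Z_+\|+K\delta\|f_n\|$. Combining the three inequalities,
$$\|h_n\|\le2K\delta\big(\|f_{n-1}\|+\|f_n\|+\|f_{n+1}\|\big)+\tfrac14\|f_n\|.$$
For $\delta\le1/(24K)$ this yields $\sum_{n\le n_0}\|h_n\|^2\le\frac14\sum_n\|f_n\|^2$. With (12) and (13), it forces $f_0=0$. Hence $q=0$, which proves the Claim and Theorem 6. ∎

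## 5. The circuit

Fix $z\in[-R,R]^N$. Theorem 1 is the case $z=0$, $R=1$.

At stage $k=2,\dots,N$, consider the chain on the first $k$ sites. Replace its last inhomogeneity by
$$\zeta(s)=z_k+\frac{1-s}s,\qquad 0\le s\le1 .$$
In (8), the dependence on $s$ is through
$$\frac1{u-\zeta(s)+i\nu_n}=\frac{s}{cs-1},\qquad c=u-z_k+1+i\nu_n .$$
Since $\operatorname{Im}c\ge\frac12$, we have $|cs-1|\ge1/(2|c|)$ for real $s$. So the charges of Theorem 6 are rational in $s$. They are polynomially bounded, with their first two derivatives, on a complex $1/\mathrm{poly}$ neighbourhood of $[0,1]$. At $s=0$ they reduce to the charges of the first $k-1$ sites.

### 5.1 A gap along the path

Let $O_1(s),\dots,O_\mu(s)$ consist of $\mathbf S^2/k^2$ and the real and imaginary parts of two lists of charges, each charge divided by $(n+1)^2$. The lists are those of Theorem 6 for $(k-1,R)$ and $(k,R')$, with $R'$ chosen below. All are evaluated on the $k$-site chain. The $O_j$ are commuting $SU(2)$-invariant Hermitian operators of norm at most $1$.

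**Lemma 9.** For a suitable $R'\le\mathrm{poly}$, the following hold.

1. For every $s\in[0,1]$, the joint eigenspaces of the $O_j(s)$ are irreducible multiplets.
2. Distinct joint eigenvalues are at sup-distance at least $\gamma=1/\mathrm{poly}$.
3. For $s>0$, these multiplets are the eigenspaces of $\mathbf t$. For $s=0$, they are the irreducible summands of $W\otimes\mathbb C^2$, where $W$ runs over the eigenspaces for $k-1$ sites.

*Proof.* By induction the spaces $W$ are irreducible; the case of one site is trivial.

We use a perturbation estimate. Suppose the joint eigenvalues of a subfamily are $\gamma_0$-separated at $s_1$, and let $o$ be one of them. The operator
$$\mathcal H_o(s)=\sum_j(O_j(s)-o_j)^2\tag{14}$$
has gap at least $\gamma_0^2$ above $0$ at $s_1$. It changes in norm by less than $\gamma_0^2/16$ when $|s-s_1|\le\gamma_0^2/\mathrm{poly}$. For such $s$, the joint eigenvalues form clusters of radius $\gamma_0/4$ about those at $s_1$, with the same total multiplicities.

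At $s=0$, the first list and $\mathbf S^2/k^2$ separate the summands of the spaces $W\otimes\mathbb C^2$ by some $\gamma_0=1/\mathrm{poly}\le k^{-2}$. For $s\le s_0=1/\mathrm{poly}$, each cluster therefore has a single spin $S$ and dimension $2S+1$. It is irreducible, so all charges act on it by scalars.

Take $R'=R+1/s_0$. For $s\ge s_0$, the second list separates distinct eigenvalues of $\mathbf t$ uniformly. Hence clusters cannot split, and multiplicities and spins are locally constant in $s$. The eigenspaces remain irreducible up to $s=1$. ∎

### 5.2 The partial twists

Let $\Pi_a(s)$ be the joint eigenprojections, which are smooth by Lemma 9. Define the partial twist $U_k=U(1)$ by Kato's linear transport equation [16]:
$$\dot U=\mathcal AU,\qquad U(0)=1,\qquad \mathcal A=\sum_a\dot\Pi_a\Pi_a .$$
The operator $\mathcal A$ is anti-Hermitian and commutes with $SU(2)$. It satisfies $\Pi_a\mathcal A\Pi_a=0$ and $[\mathcal A,\Pi_a]=\dot\Pi_a$. Thus $U_k$ is unitary and carries each multiplet at $s=0$ to its continuation at $s=1$.

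By Lemma 9 and induction, $U_N\cdots U_2$ maps the Schur basis to an eigenbasis of $\mathbf t$. This defines $\psi_{\alpha,m}$. The Schur transform has circuits of size $\mathrm{poly}(N,\log(1/\varepsilon))$ [17], so it remains to implement $U_k$.

We use a several-operator version of quasi-adiabatic continuation [16]. Let $V$ be uniformly distributed on the $2\mu$ unitaries $e^{\pm iO_j(s)}$, and set
$$\Phi(Z)=\mathbb E\,VZV^\dagger,\qquad \mathcal C=\mathbb E\,\dot VV^\dagger .$$
Let $o_{ja}$ be the eigenvalue of $O_j$ on $\Pi_a$. Then
$$\dot VV^\dagger=\pm i\sum_a\dot o_{ja}\Pi_a+\mathcal A-V\mathcal AV^\dagger.$$
The first term cancels on averaging over the sign, so $\mathcal C=\mathcal A-\Phi(\mathcal A)$.

The map $\Phi$ multiplies the block $\Pi_aZ\Pi_b$ by $\mu^{-1}\sum_j\cos(o_{ja}-o_{jb})$. These differences have modulus at most $2$, and for $a\ne b$ one has modulus at least $\gamma$. So for $a\ne b$ the multiplier has modulus at most $1-\gamma^2/(4\mu)$. Working in the Hilbert–Schmidt norm, we obtain
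$$\Big\|\mathcal A-\sum_{l<l_0}\Phi^l(\mathcal C)\Big\|\le 2^N\,\mathrm{poly}\cdot e^{-l_0\gamma^2/(4\mu)}.\tag{15}$$
This is at most $\varepsilon/(2N)$ for some $l_0=\mathrm{poly}(N,\log(1/\varepsilon))$.

### 5.3 Implementation

A *block encoding* of $Z$ with normalization $\beta$ is a circuit whose block with all ancillas in $|0\rangle$ is $Z/\beta$. We use the following standard results [18].

- Products and linear combinations of block encodings can be block encoded. Normalizations multiply in products, and add with the absolute coefficients in linear combinations.
- Suppose a Hermitian $Z(s)$ has a block encoding with normalization $\beta$, controlled by a binary register for $s$, and $\|\dot Z\|\le D$. Its time-ordered evolution on $[0,1]$ can be implemented to error $\varepsilon$ with $\mathrm{poly}(\beta,\log((2+D)/\varepsilon))$ calls and polynomially many further gates.

By §4.1, each charge is an auxiliary trace of a product of $k$ matrices of polynomial dimension. The first $k-1$ are explicit unitaries independent of $s$, so they can be compiled efficiently. The last is a combination of at most four fixed matrices of polynomial norm, with the rational coefficients in $s$ described above.

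The normalized auxiliary trace is the matrix element in a maximally entangled state of the auxiliary space and a copy of it. Also, $\mathbf S^2$ is a sum of two-qubit terms. Hence $O_j(s)$ and $\dot O_j(s)$ have efficient controlled block encodings with polynomial normalization.

We can therefore implement each $V$ as a unitary. We can also block encode $\mathcal C$, using
$$\dot VV^\dagger=\pm i\int_0^1e^{\pm iyO_j}\,\dot O_j\,e^{\mp iyO_j}\,dy$$
with $y$ held in a binary register.

The operator $\Phi^l(\mathcal C)$ is an average of $V_1\cdots V_l\,\mathcal C\,V_l^\dagger\cdots V_1^\dagger$. Using $l$ index registers, it has a block encoding with the same normalization as $\mathcal C$. So the anti-Hermitian sum in (15) has an efficient block encoding. Its normalization and its $s$-derivative are bounded by $\mathrm{poly}(N,\log(1/\varepsilon))$.

Simulating this generator implements $U_k$. Every subroutine has cost polylogarithmic in its inverse error, and errors add over polynomially many calls. This proves Theorem 1. ∎

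**Remark.** The unitary $\mathcal F(z)=(U_N\cdots U_2)^{-1}$ is a factorizing twist up to phases. Let $\check R$ be the unitary $R$-matrix that intertwines the chains with $z$ and $z'$, where $z'$ exchanges $z_j$ and $z_{j+1}$. Then $\mathcal F(z')\check R\mathcal F(z)^{-1}$ permutes the Schur multiplets. It is continuous in $z$ and equals $1$ when $z_j=z_{j+1}$. It therefore acts by a phase on each multiplet.

## 6. Solving the Bethe equations

Fix degrees $d<d'$ with $d+d'=N+1$. For any real monic $Q,P$ of these degrees, with no $u^d$ term in $P$, define $T_n$ by (4). Put $w=T_0$ and $t=T_1$. Then (1) and (3) hold identically, by the Plücker relation.

The Bethe equations in Wronskian form prescribe the value of the quadratic map
$$\mathcal W:\mathbb R^N\to\mathbb R^N,\qquad(Q,P)\mapsto w.$$
In this section, $|\cdot|$ applied to a polynomial denotes the largest modulus of a coefficient.

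**Lemma 10.** At a pair $(Q,P)$ coming from an eigenvalue with $z\in[-R,R]^N$, the Jacobian of $\mathcal W$ is invertible. Its inverse has norm at most $2^{\mathrm{poly}(N,\log R)}$.

*Proof.* Write $M$ for any bound of this form. The coefficients of $t$ are bounded by $M$, and by back substitution so are those of $Q$ and $P$.

Take a real tangent vector $(\dot Q,\dot P)$, and put $q=\dot t-2\dot w$ and $\Psi=q/(w^+w^-)$. Expanding (4) in the shift shows that $t-2w$ has degree at most $N-2$, and that its $u^{N-2}$ coefficient depends only on $d,d'$. Hence $\deg q\le N-3$.

Define $\Omega_n$ and $I_n$ as in §3, with $\dot T$ in place of $\tilde T$. Differentiating (1) gives, with $\lambda=u+i\nu_n$,
$$\Psi(\lambda)T_n^2=\Omega_n(u)-\Omega_{n-1}(u-\tfrac i2)+\frac{\chi_nT_n}{w^+(\lambda)w^-(\lambda)},$$
where
$$\chi_n=\dot w^-(\lambda)T_{n+1}^++\dot w^+(\lambda)T_{n-1}^--2\dot w(\lambda)T_n .$$
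The top homogeneous parts in $\chi_n$ cancel, so its total degree in $(u,n)$ is at most $2N-1$.

Multiply by $\Psi(x-i\nu_n)$, integrate over $\mathbb R$, and sum over $n\ge1$. The term containing $\chi_n$ has integrand at most $M|\dot w||q|(|x|+n)^{-3}$. Its total contribution is therefore at most $M|\dot w||q|$.

Since $\dot T_n$ has total degree at most $N$, we have $I_n\to0$ as before. Finally,
$$\Omega_0=\frac{wq^++2w\dot w^+-\dot w\,t^+}{w(u+i)}.$$
The first summand contributes $\int_{\mathbb R}|q(x+\frac i2)/w(x+i)|^2dx$ to $I_0$, and the others contribute at most $M|\dot w||q|$. Therefore
$$\int_{\mathbb R}\Big|\frac{q(x+i/2)}{w(x+i)}\Big|^2dx+\sum_{n\ge1}\int_{\mathbb R}T_n(x)^2|\Psi(x+i\nu_n)|^2dx\le M|\dot w||q| .$$
For polynomials of degree at most $N$, the coefficient norm is at most $2^{O(N)}$ times the $L^2$ norm on $[0,1]+\frac i2$. So the first integral is at least $|q|^2/M$.

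Thus $|q|\le M|\dot w|$, and hence $|\dot t|\le M|\dot w|$. Differentiating the back substitution gives $|\dot Q|+|\dot P|\le M|\dot w|$. ∎

*Proof of Theorem 2.* We follow the multiplet labelled by $\alpha$ through the stages of §5, starting from $Q=1$, $P=u^2$ on one site. At stage $k$ put $s=e^{-v}$. Then $\zeta=e^v-1$ and $w=u^{k-1}(u-\zeta)$.

We use the following case of the Newton–Kantorovich theorem. Suppose a quadratic system of polynomial size has coefficients, a solution, and an inverse Jacobian at that solution, all bounded by $2^{\mathrm{poly}(N)}$. Then Newton's method converges quadratically from within distance $2^{-\mathrm{poly}(N)}$ of the solution. It reaches error $\varepsilon$ in $\mathrm{poly}(N,\log(1/\varepsilon))$ bit operations.

*Starting a stage.* Let $(Q_0,P_0)$, of degrees $(d_0,d_0')$, be the homogeneous solution for $k-1$ sites. The new degrees $(d,d')$ are $(d_0,d_0'+1)$ if $S_k>S_{k-1}$, and $(d_0+1,d_0')$ otherwise.

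As in Eremenko and Gabrielov's treatment of Wronski maps [19], keep the old normalization of the coefficients and add the new leading coefficient $y$ as an unknown. With a further unknown $c$, and $\xi=1/\zeta$, consider
$$-i(P^+Q^--P^-Q^+)=c\,u^{k-1}(1-\xi u).\tag{16}$$
At $\xi=0$, this has the solution $(Q_0,P_0)$ with $y=0$ and $c=d_0'-d_0$.

The Jacobian there is block triangular. The $u^k$ equation is $(d'-d)y=-c\xi$, and the $u^{k-1}$ equation then determines $c$. The remaining block is $d_0'-d_0$ times the Jacobian of Lemma 10 for $k-1$ sites. So for $|\xi|\le2^{-\mathrm{poly}(N)}$, there is a locally unique analytic branch of solutions, which Newton's method computes.

This is the required branch. Along the labelled multiplet, $T_n/(-\zeta)$ tends to the eigenvalue for $k-1$ sites as $\zeta\to\infty$. By (4), $\operatorname{span}(Q,P)$ tends to $\operatorname{span}(Q_0,P_0)$. Local uniqueness identifies the two branches for small $\xi>0$, and analyticity identifies them throughout the interval.

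Restoring the monic normalization requires division by $y=-c\xi/(d'-d)$. We can thus compute $(Q,P)$ efficiently on $[v_0,v_0+1]$, for some $v_0=\mathrm{poly}(N)$.

*Continuing to $v=0$.* By Lemma 9, the lowest spectral projection $\Pi(s)$ of (14) extends holomorphically, with norm at most $2$, to a disc of radius $1/\mathrm{poly}(N)$ about each $s_1\in[0,1]$. This follows from the Neumann series for the resolvent.

We have $t=\operatorname{tr}(\Pi\,\mathbf t)/(2S_k+1)$. By back substitution, the coefficient vector $\mathbf y(v)$ of $(Q,P)$ is therefore holomorphic within some distance $r=1/\mathrm{poly}(N)$ of $[0,v_0+1]$. It is bounded there by $M=2^{\mathrm{poly}(N)}$.

Choose an integer $l$ and a grid on $[0,v_0+1]$ containing $0$, with step $h=r/(4l)$. By Cauchy's estimate, every $l$th finite difference of $\mathbf y$ on this grid is at most
$$h^l\,l!\,r^{-l}M\le4^{-l}M.$$
Suppose $l$ consecutive values are known to error $8^{-l}$. Polynomial extrapolation then predicts the next value to error $4^{-l}(M+1)$.

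For a sufficiently large $l=\mathrm{poly}(N)$, Lemma 10 places this prediction within the region of Newton convergence. Newton's method restores the error to $8^{-l}$, so errors do not accumulate. The first $l$ values come from (16), and $v=0$ is reached after polynomially many steps.

All bounds at a stage depend only on $N$, so they do not compound between stages. After stage $N$, refine $(Q,P)$ to the required accuracy. Formula (4) gives $t$, and the energy is $i\,t'(i/2)/t(i/2)$ with $|t(i/2)|=1$. ∎
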